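\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prty}[thm]{Property}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\title{Almost all hypersurfaces are determined by their zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G35, 11F80 (primary), 14C34, 14G20, 11N36 (secondary)}

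\begin{document}

\begin{abstract}
We order by height the smooth hypersurfaces of dimension $n\geq 2$ and degree $d\geq 3$ over a number field. Leaving aside four pairs $(n,d)$, we show that for almost every $X$, any hypersurface with the same zeta function as $X$ has the same rational Hodge structure. It is isomorphic to $X$ whenever the generic Torelli theorem holds for $(n,d)$. No condition is placed on the height or the reduction of the second hypersurface. For surfaces of degree at least 5 and threefolds of degree at least 6, the statement on Hodge structures holds with any smooth projective variety in its place. Almost every quintic surface is determined by its zeta function among all smooth projective varieties.
\end{abstract}

\maketitle

\section{Introduction}

Call two smooth, projective, geometrically connected varieties over a number field \emph{zeta-equivalent} if their reductions have the same zeta function at all but finitely many primes. The isogeny theorem of Faltings \cite{Fal} says that zeta-equivalent abelian varieties are isogenous. Landesman, Swaminathan, Tao and Xu \cite{LSTX}, extending a theorem of Duke \cite{Duke}, showed that in a rational family with full symplectic monodromy, almost every member has irreducible $l$-torsion for all $l$. Such a member is therefore determined by its zeta function among abelian varieties. For arbitrary varieties, the Tate and semisimplicity conjectures \cite{Tate} predict that zeta-equivalent varieties have isomorphic rational Hodge structures. The known isogeny theorems rest on abelian varieties, and these do not account for the cohomology of a very general surface of degree at least 5 in $\PP^3$ \cite[\S7]{DelK3}. In this paper we prove the predicted isogeny theorem for almost all hypersurfaces.

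The closest earlier work is that of Lawrence and Venkatesh \cite{LV}. They fix a Galois representation and a prime $p$, and consider the hypersurfaces with good reduction at $p$ that realize this representation. Their periods are constrained by the centralizer of the crystalline Frobenius, and the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT} shows that they are not Zariski dense when $n$ and $d$ are large. We borrow both of these ideas. However, non-density leaves room for infinitely many hypersurfaces with a given zeta function. To reduce the number to one, we let both hypersurfaces vary, and we use a sieve to choose $p$ according to the first. The main difficulty is that nothing is known about the second. Its height is unbounded, and it may have bad reduction at every prime chosen by the sieve. We show that it is nevertheless confined to finitely many $p$-adic polydiscs, on which a theorem of Shimizu \cite{Shi} provides a period map. The use of that theorem in the absence of good reduction is due to Betts and Stix \cite{BS}.

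Section \ref{sec-sieve} contains the sieve. In section \ref{sec-general} we compare two arbitrary families, the outcome being Theorem \ref{thm-general}. In section \ref{sec-app} we apply it to hypersurfaces. The results are as follows.

Let $K$ be a number field, and let $U\subset\PP^N_K$ be the space of smooth hypersurfaces of degree $d$ in $\PP^{n+1}$. A statement holds for \emph{almost all} $X$ if the points of $U(K)$ at which it fails have density zero when ordered by height. We assume that
\begin{equation}\label{eq-range}
n\geq 2,\qquad d\geq 3,\qquad (n,d)\notin\{(2,3),(2,4),(3,3),(4,3)\}.
\end{equation}
Call $(n,d)$ a \emph{Torelli pair} if, for a very general complex hypersurface $X$ of this type, every smooth hypersurface of the same type whose primitive rational Hodge structure is isomorphic to that of $X$ is itself isomorphic to $X$. By Donagi \cite{Don} and Cox and Green \cite{CG}, in the form given in \cite[Theorem 0.2]{Voi}, a pair in \eqref{eq-range} is a Torelli pair unless possibly $d\mid n+2$, or $d=4$ and $4\mid n$. Voisin \cite{Voi} treats the first series for large $d$ and the second for large $n$. See also \cite[Appendix A]{LZh} for the second series.

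\begin{thm}\label{thm-main}
Let $(n,d)$ satisfy \eqref{eq-range}, and let $D\geq 1$. Almost all $X\in U(K)$ have the following property. Let $L/K$ be an extension of degree at most $D$, and let $Y\in U(L)$ be zeta-equivalent to $X_L$. Then for every embedding $L\to\C$ there is an isomorphism of Hodge structures
\[
H^n(X(\C),\Q)\cong H^n(Y(\C),\Q).
\]
If $(n,d)$ is a Torelli pair, then $Y\cong X_L$ over $L$.
\end{thm}

In low dimension we need not assume that $Y$ is a hypersurface.

\begin{thm}\label{thm-all}
Let $n=2$ and $d\geq 5$, or let $n=3$ and $d\geq 6$. Let $D\geq1$. Almost all $X\in U(K)$ have the following property. Let $[L:K]\leq D$, and let $Y$ be any smooth, projective, geometrically connected variety over $L$ that is zeta-equivalent to $X_L$. Then for every embedding $L\to\C$ and every $i$, the Hodge structures $H^i(X(\C),\Q)$ and $H^i(Y(\C),\Q)$ are isomorphic. If $(n,d)=(2,5)$, then $Y\cong X_L$ over $L$.
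\end{thm}

We also obtain cases of the Tate conjecture in which one factor is arbitrary.

\begin{cor}\label{cor-tate}
Let $(n,d)$ be a Torelli pair satisfying \eqref{eq-range}, and let $l$ be a prime. For almost all $X\in U(K)$ and for every $Y\in U(K)$, each class in
\[
H^n_{\mathrm{prim}}(X_{\overline K},\Q_l)\otimes H^n_{\mathrm{prim}}(Y_{\overline K},\Q_l)(n)
\]
that is fixed by an open subgroup of $G_K$ lies in the span of the algebraic classes. If $n$ is odd, then all $l$-adic Tate classes on $X\times Y$, in every codimension, lie in this span.
\end{cor}

We know of no earlier result of this kind for hypersurfaces whose cohomology is not governed by abelian varieties. The four pairs omitted in \eqref{eq-range} are all governed by them. The method gives no rate at which the density of exceptions tends to zero, and it needs the bound on $[L:K]$. The notation is collected in appendix \ref{notation}.

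\section{Sieve theory}\label{sec-sieve}

In this section and the next, $U$ is any dense open subset of $\PP^N_K$. Let $B_K(x)$ be the set of points of $\PP^N(K)$ of height at most $x$. The \emph{upper density} of a set $E\subset\PP^N(K)$ is
\[
\limsup_{x\to\infty}\frac{|E\cap B_K(x)|}{|B_K(x)|}.
\]
For a prime $\fp$ of $K$, let $\nu_\fp$ be the probability measure on $\PP^N(K_\fp)$ that gives the same mass to all points of $\PP^N(\cO_K/\fp^m)$, for each $m$. We use two known results. The first combines Hilbert irreducibility for $l$-adic representations with the large sieve \cite[\S\S10.6, 13.1]{Ser}.

\begin{thm}[Serre]\label{thm-serre}
Let $\rho:\pi_1(U)\to\GL_b(\Q_l)$ be continuous. The points $t\in U(K)$ at which the image of $G_K$ is smaller than the image of $\rho$ form a thin set, and thin sets have density zero.
\end{thm}

\begin{lma}\label{lma-sieve}
Let $\cL_0$ be a finite set of primes, and for $\fp\in\cL_0$ let $\Omega_\fp\subset\PP^N(K_\fp)$ be open. The points of $\PP^N(K)$ that lie in no $\Omega_\fp$ have upper density at most $\prod_{\fp\in\cL_0}(1-\nu_\fp(\Omega_\fp))$.
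\end{lma}

\begin{proof}
Points of bounded height equidistribute in $\prod_{\fp\in\cL_0}\PP^N(K_\fp)$ for the product measure \cite[\S6.2]{Pey}. Apply this to the closed set given by the product of the complements of the $\Omega_\fp$.
\end{proof}

\subsection{Families and their monodromy}
By a \emph{family} over a smooth quasi-projective variety we mean a smooth projective morphism with geometrically connected fibres of dimension $n$, together with a relatively ample line bundle. For a family $\cX\to U$ we write $V_l$, $V_{\dR}$ and $V_B$ for the primitive cohomology in degree $n$. These are an $l$-adic local system, a filtered vector bundle with connection, and, over $\C$, a variation of rational Hodge structures. A further subscript $t$ denotes the fibre at $t$. Let $b$ be their rank. Let $G$ be the identity component of the isometry group of the cup product, so that $G$ is a form of $\mathrm{Sp}_b$ or $\mathrm{SO}_b$ according as $n$ is odd or even.

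\begin{prty}\label{prty1}
We have $b\geq 9$, and the Zariski closure of the geometric monodromy group of $\cX\to U$ contains $G$.
\end{prty}

By the comparison with \'etale cohomology, this does not depend on the embedding $K\to\C$, and it may be tested on $V_l$ for any $l$. Together with Theorem \ref{thm-serre} it gives the following.

\begin{lma}\label{lma-irred}
Assume Property \ref{prty1}, and fix a prime $l$. For almost all $t\in U(K)$, every open subgroup of $G_K$ acts absolutely irreducibly on $V_{l,t}$.
\end{lma}

\begin{proof}
If the image of $G_K$ contains the geometric monodromy group, then the Zariski closure of the image of any open subgroup contains $G$.
\end{proof}

\subsection{The sieving sets}
Fix a prime $l$. Call an element of $\GL_b(\Q_l)$ \emph{regular} if each of its positive powers has $b$ distinct eigenvalues.

\begin{lma}\label{lma-regular}
Assume Property \ref{prty1}. There are $c>0$, an infinite set $\cL$ of primes $\fp\nmid l$ with $K_\fp=\Q_p$, and compact open sets $\Omega_\fp\subset U(K_\fp)$ with $\nu_\fp(\Omega_\fp)\geq c$, such that the following holds. For $t\in\Omega_\fp$ the polarized fibre $\cX_t$ has good reduction, and Frobenius acts on $V_{l,t}$ by a regular element.
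\end{lma}

\begin{proof}
The eigenvalues of all elements of $\GL_b(\Q_l)$ lie in one finite extension of $\Q_l$. If this extension contains $M$ roots of unity, then $\gamma$ is regular exactly when $\gamma^M$ has distinct eigenvalues. This is a Zariski open condition, and it is non-empty on $G$. So the geometric monodromy group contains a regular element $\gamma_0$. Choose a lattice $\Lambda$ stable under $\pi_1(U)$, and choose $m$ such that all elements of $\GL(\Lambda)$ congruent to $\gamma_0$ modulo $l^m$ are regular.

Let $\Gamma$ be the image of the geometric monodromy group in $\GL(\Lambda/l^m\Lambda)$, and let $K_1$ be the field of constants of the covering defined by $\Lambda/l^m\Lambda$. Over $K_1$ we have a geometrically irreducible \'etale covering of $U$ with group $\Gamma$. Spread out this covering and the family over a localization of the ring of integers. Let $\cL$ consist of the primes of $K$ above those sufficiently large $p$ that split completely in $K_1$. For $\fp\in\cL$ the reduced covering is defined over $\F_p$ and is geometrically irreducible with group $\Gamma$.

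By Lang's Chebotarev theorem \cite{Lang}, in the uniform version of \cite{Eke}, at least $p^N/|\Gamma|-O(p^{N-1/2})$ points of the reduction of $U$ have Frobenius conjugate to $\gamma_0$ in $\Gamma$. The implied constant is independent of $\fp$. Let $\Omega_\fp$ be the union of the residue discs of these points. For large $p$ its measure is at least $c=1/(2|\Gamma|)$.
\end{proof}

\section{General machinery}\label{sec2}\label{sec-general}

We keep the family $\cX\to U$ and the prime $l$. We add a second family $\cY\to U'$, where $U'$ is any smooth connected quasi-projective variety over $K$, and we mark its invariants with a prime. We assume that its fibres have the same dimension and the same primitive Hodge numbers in degree $n$ as those of $\cX$. Nothing is assumed about its monodromy.

Let $\check D$ be the $G(\C)$-orbit of a Hodge filtration of $V_B$, and put $\Delta=\dim\check D$. Let $\delta$ be the largest rank of the differential of the period map of $V'_B$. This rank can be read off from $V'_{\dR}$, so it does not depend on the embedding in $\C$.

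\begin{prty}\label{prty2}
We have $\delta+b\leq\Delta$.
\end{prty}

We will pass from $\Q_p$ to $\C$ by means of formal power series. Let $k$ be a field containing $K$, and let $t\in U(k)$ and $u\in U'(k)$. The connection trivializes $V_{\dR}$ over the formal neighbourhood $\widehat U_t$. The Hodge filtration then defines a map $P$ from $\widehat U_t$ to a variety of flags in $V_{\dR,t}$. Define $P'$ on $\widehat U'_u$ in the same way. When $k=\C$ these are the Taylor expansions of the period maps. A \emph{formal match} at $(t,u)$ consists of
\begin{enumerate}
\item a linear subspace $T\subset\Hom(V_{\dR,t},V'_{\dR,u})$ of dimension $b$,
\item a formal morphism $\sigma:\widehat U_t\to\widehat U'_u$, and
\item a formal map $g:\widehat U_t\to T$, with $g(t)$ invertible,
\end{enumerate}
such that
\begin{equation}\label{eq-match}
g\cdot P=P'\circ\sigma .
\end{equation}
A formal match over $k$ gives one over every extension of $k$.

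\subsection{Charts}
Let $k$ be a finite extension of $\Q_p$, where $p\neq l$, and consider $\cY\to U'$ over $k$. The local system $V'_p$ is de Rham, and its associated filtered bundle with connection is $V'_{\dR}$ \cite[Theorem 1.10]{Sch}. Here the passage to primitive cohomology needs only functoriality, since locally on the base it is the kernel of restriction to a smooth hyperplane section. We will use the following two theorems. The first is \cite[Theorems 1.3 and 3.9]{LZ}. The second is due to Shimizu \cite{Shi}, and we quote it in the form of \cite[Theorem 3.22]{BS}.

\begin{thm}[Liu--Zhu]\label{thm-LZ}
A $p$-adic local system on a smooth geometrically connected rigid analytic variety over $k$ is de Rham if its stalk at one classical point is de Rham. The formation of the associated filtered bundle with connection commutes with pullback.
\end{thm}

\begin{thm}[Shimizu]\label{thm-Shi}
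Let $\mathbb E$ be a de Rham local system on a closed polydisc $\BB$ over $k$, whose associated bundle has a basis of horizontal sections. For $w,w'\in\BB(k)$ there is an isomorphism $D_{\mathrm{pst}}(\mathbb E_w)\cong D_{\mathrm{pst}}(\mathbb E_{w'})$ of $(\varphi,N,G_k)$-modules that induces parallel transport on the fibres of the bundle.
\end{thm}

A \emph{chart} for $\cY\to U'$ over $k$ consists of a closed polydisc $\BB$, the complement $\BB^\circ$ of some (possibly none) of its coordinate hyperplanes, and an \'etale map $\psi:\BB^\circ\to (U')^{\mathrm{an}}$. We require that $\psi^*V'_p$ extend to a de Rham local system on $\BB$, that this extension be semistable at the origin, and that its bundle have a basis of horizontal sections. A chart remains a chart after a finite extension of $k$.

Given a chart, let $E'$ be the $k$-vector space of horizontal sections. The filtration defines an analytic map $F'$ from $\BB$ to a variety of flags in $E'$. Let $p^f$ be the order of the residue field of $k$. By Theorem \ref{thm-Shi} the stalks at all $w\in\BB(k)$ are semistable, and the $k$-linear extension of $\varphi^f$ is an automorphism $\Phi'$ of $E'$ that does not depend on $w$. Thus for $w\in\BB^\circ(k)$, the filtered vector space with linearized Frobenius attached to $V'_{p,\psi(w)}$ is
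\begin{equation}\label{eq-triple}
(E',F'(w),\Phi').
\end{equation}

The set $U'(k)$ is usually not compact. The next proposition takes the place of a bound on the height of the second variety. Its $l$-adic part is close in spirit to Kisin's local constancy theorem \cite{Kis}.

\begin{prop}\label{prop-charts}
There are a finite extension $k'/k$ and finitely many charts over $k'$ with the following property. Every $u\in U'(k)$ at which $V'_{l,u}$ is unramified is of the form $\psi(w)$, for one of these charts and some $w\in\BB^\circ(k')$.
\end{prop}

\begin{proof}
Choose a smooth projective compactification $\overline U{}'$ whose boundary is a simple normal crossings divisor. Since $\overline U{}'(k)$ is compact, it is enough to prove the statement for the points $u$ in some neighbourhood of a given $u_0\in\overline U{}'(k)$.

Take local parameters $z_1,\ldots,z_m$ at $u_0$ in which the boundary is $z_1\cdots z_a=0$, where $a=0$ is allowed. For $e\geq1$, let $W$ be the covering of a Zariski neighbourhood of $u_0$ obtained by adjoining $w_i=z_i^{1/e}$ for $i\leq a$. Put $w_i=z_i$ for $i>a$, and let $o\in W(k)$ be the point above $u_0$. We shrink $W$ so that the $w_i$ are \'etale coordinates and the divisors $w_i=0$ are geometrically irreducible. Fix an embedding $k\to\C$, and let $T_1,\ldots,T_a$ be the monodromy operators of $V'_B$ around the divisors $w_1=0,\ldots,w_a=0$ near $o$. Fix a stable lattice $\Lambda'$ in $V'_l$. By the monodromy theorem and Abhyankar's lemma, we can choose $e$ so that the $T_i$ are unipotent and $\Lambda'/l\Lambda'$ extends to a local system on $W$.

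Let $k'$ be a finite extension that contains the $e$-th roots of all elements of $k$, and over which the stalk of $\Lambda'/l\Lambda'$ at $o$ is trivial. The image of any neighbourhood of $o$ in $W(k')$ then contains a neighbourhood of $u_0$ in $\overline U{}'(k)$.

\emph{Suppose first that $T_i=1$ for all $i$.} By purity, $V'_p$ extends to a local system on $W$. On a polydisc around $o$ this extension is de Rham, by Theorem \ref{thm-LZ}. On a smaller polydisc its connection has a basis of horizontal sections, since the formal solutions converge near $o$. After enlarging $k'$ the stalk at $o$ is semistable \cite{Ber}. This gives one chart that covers all $u\in U'(k)$ near $u_0$.

\emph{Suppose now that some $T_i\neq1$.} We show that $V'_{l,u}$ is ramified for all $u\in U'(k)$ near $u_0$. By \cite[Theorem 3.3]{CK}, the weight filtration of $\sum c_i\log T_i$ is the same for all positive real $c_1,\ldots,c_a$. If one of these sums were zero, all of them would be, and then every $T_i$ would be trivial. Hence
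\begin{equation}\label{eq-cone}
T_1^{c_1}\cdots T_a^{c_a}\neq1\qquad\text{for all positive integers }c_1,\ldots,c_a .
\end{equation}

The local system $\Lambda'/l\Lambda'$ is trivial on a small polydisc around $o$ over $k'$. Let $R$ be the ring of integers of the completed maximal unramified extension of $k'$, and let $\pi$ be a uniformizer of $k'$. After rescaling the $w_i$ we obtain a morphism
\[
\Spec R[[w_1,\ldots,w_m]]\Bigl[\frac{1}{\pi w_1\cdots w_a}\Bigr]\longrightarrow U'
\]
along which $\Lambda'/l\Lambda'$ is trivial. The pullback of $V'_l$ therefore has pro-$l$ monodromy. By \cite[XIII, 5.3]{SGA1}, this monodromy factors through the Galois group $\Z_l(1)^{a+1}$ of the covering that extracts all $l$-power roots of $\pi,w_1,\ldots,w_a$. Let $\gamma_0,\ldots,\gamma_a$ be the images of the corresponding generators. They commute.

Restrict to the formal arc $w_i=s^{c_i}$ for $i\leq a$ and $w_i=0$ for $i>a$, over an algebraically closed field of constants of characteristic zero. The monodromy around $s=0$ is topologically generated by $\prod_{i=1}^a\gamma_i^{c_i}$. It can also be computed over $\C$, so \eqref{eq-cone} gives
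\begin{equation}\label{eq-cone2}
\gamma_1^{c_1}\cdots\gamma_a^{c_a}\neq1\qquad\text{for all positive integers }c_1,\ldots,c_a .
\end{equation}
Next restrict to a point $w$ with coordinates in $\pi\cO_{k'}$ and $w_1\cdots w_a\neq0$. Writing $v$ for the normalized valuation of $k'$, the image of inertia at $w$ is topologically generated by
\[
\gamma_0\gamma_1^{v(w_1)}\cdots\gamma_a^{v(w_a)}.
\]
If this element is trivial for one point $w$, then by \eqref{eq-cone2} it is non-trivial for every $w'$ with $v(w'_i)>v(w_i)$ for all $i\leq a$. So it is non-trivial at all points sufficiently close to $o$, as claimed.
\end{proof}

\subsection{Deforming an isomorphism}
We use the following facts on subanalytic subsets of $\Z_p^m$, due to Denef and van den Dries \cite[\S\S1, 3]{DD}.
\begin{enumerate}
\item They are closed under Boolean operations and projections, hence under first order definitions.
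\item Each is a finite disjoint union of subanalytic sets that are analytic submanifolds.
\item Taking the closure does not increase the dimension. In particular, the closure of a subanalytic set with empty interior has measure zero.
\item A subanalytic surjection has a subanalytic section, and a subanalytic function on a ball is analytic on some smaller ball.
\end{enumerate}

\begin{lma}\label{lma-section}
Let $\Sigma\subset\Z_p^N\times\Z_p^M$ be subanalytic. There is a closed set $B\subset\Z_p^N$ of measure zero such that through every point of $\Sigma$ not lying over $B$ there passes an analytic local section of $\Sigma\to\Z_p^N$.
\end{lma}

\begin{proof}
By (2) we may assume that $\Sigma$ is a manifold. Let $C\subset\Sigma$ be the set of points where the projection is not a submersion. Tangent spaces are first order definable, so $C$ and its image are subanalytic. If the image had an interior point, then by (4) there would be an analytic local section with values in $C$. This is impossible, since the projection is a submersion along any analytic section. By (3), the closure $B$ of the image of $C$ has measure zero. At points outside $C$ the implicit function theorem gives the required section.
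\end{proof}

\begin{prop}\label{prop-local}
Let $\fp$ and $\Omega_\fp$ be as in Lemma \ref{lma-regular}, and let $k$ be a finite extension of $K_\fp=\Q_p$. There is a closed set $B_\fp\subset\Omega_\fp$ of measure zero with the following property. Suppose that $t\in\Omega_\fp\setminus B_\fp$ and $u\in U'(k)$, that $V'_{l,u}$ is unramified, and that $V'_{p,u}\cong V_{p,t}$ as representations of $G_k$. Then there is a formal match at $(t,u)$ over a finite extension of $k$.
\end{prop}

\begin{proof}
The compact set $\Omega_\fp$ is a finite disjoint union of balls, each of which is the set of $\Q_p$-points of a chart for $\cX\to U$ in affine coordinates. Extend these charts, and those of Proposition \ref{prop-charts}, to a common field $k'$. It suffices to treat one ball, which we identify with $\Z_p^N$, and one chart $\psi:\BB^\circ\to (U')^{\mathrm{an}}$. Write $(E,F,\Phi)$ and $(E',F',\Phi')$ for their data, as in \eqref{eq-triple}.

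The fibres over $\Omega_\fp$ have good reduction. By the crystalline comparison theorem and \cite{KM}, applied in degrees $n$ and $n-2$, the characteristic polynomial of $\Phi$ is that of a power of Frobenius on $V_{l,t}$. Hence $\Phi$ has $b$ distinct eigenvalues. Put
\[
T=\{g\in\Hom_{k'}(E,E'):g\Phi=\Phi'g\}.
\]
If $T$ contains no isomorphism, then no pair $(t,u)$ as in the statement comes from these two charts. Otherwise $T$ is isomorphic to the commutant of $\Phi$, so it has dimension $b$. Fix an $\cO_{k'}$-lattice $T_0\subset T$, and let
\[
\Sigma=\{(t,w,g)\in\Z_p^N\times\BB^\circ(k')\times T_0:\ g\text{ is invertible and }gF(t)=F'(w)\}.
\]
A $\Z_p$-basis of $\cO_{k'}$ identifies $\BB(k')\times T_0$ with some $\Z_p^M$. The set $\Sigma$ is locally defined by the vanishing and non-vanishing of analytic functions on the compact space $\Z_p^N\times\Z_p^M$, so it is subanalytic. Let $B$ be the set given by Lemma \ref{lma-section}, and let $B_\fp$ be the union of these sets over all pairs of charts.

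Now let $(t,u)$ be as in the statement, and write $u=\psi(w)$. The isomorphism $V_{p,t}\cong V'_{p,u}$ induces an invertible $g\in T$ with $gF(t)=F'(w)$. After scaling we have $g\in T_0$, so $(t,w,g)\in\Sigma$. Since $t\notin B_\fp$, this point lies on an analytic section $t'\mapsto(t',w(t'),g(t'))$. The components of $w(t')$ and $g(t')$ are power series in $t'-t$ with coefficients in $k'$. The relation
\[
g(t')F(t')=F'(w(t'))
\]
holds on a ball in $\Q_p^N$, so it holds as an identity of power series. Identify $E$ with $V_{\dR,t}$ and $E'$ with $V'_{\dR,u}$. The expansions of $F$ and $F'$ are then $P$ and $P'\circ\psi$, so \eqref{eq-match} holds with $\sigma(t')=\psi(w(t'))$.
\end{proof}

\subsection{The Ax--Schanuel theorem}
In this subsection we work over $\C$. We need the following case of \cite[Theorem 1.1]{BT}.

\begin{thm}[Bakker--Tsimerman]\label{thm-BT}
Let $S$ be a smooth irreducible variety carrying a polarizable integral variation of Hodge structures. Let $H$ be the identity component of the Zariski closure of its monodromy group, and let $\check D_H$ be the $H(\C)$-orbit of a Hodge filtration. Let $\mathfrak B\subset S$ be a ball, and let $Z\subset\check D_H$ be an irreducible closed algebraic subvariety. Let $A_1$ be an irreducible component of the preimage of $Z$ under the period map $\mathfrak B\to\check D_H$. If
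\[
\codim_SA_1<\codim_{\check D_H}Z,
\]
then $A_1$ is not Zariski dense in $S$.
\end{thm}

An \emph{isogeny correspondence} is an irreducible closed subvariety $S\subset U_\C\times U'_\C$ that dominates $U_\C$, such that $V_{B,t}\cong V'_{B,u}$ as rational Hodge structures for every $(t,u)\in S$.

\begin{prop}\label{prop-AS}
Assume Properties \ref{prty1} and \ref{prty2}. If there is a formal match at $(t,u)\in U(\C)\times U'(\C)$, then $(t,u)$ lies on an isogeny correspondence.
\end{prop}

\begin{proof}
The relation \eqref{eq-match} is a system of convergent analytic equations in $\sigma$ and $g$. By Artin's approximation theorem \cite[Theorem 1.2]{Art}, we may assume that $\sigma$ and $g$ are holomorphic on a ball around $t$, with their values at $t$ unchanged. We shrink the ball so that $g$ is invertible on it. Let $S$ be the Zariski closure of the graph of $\sigma$. It is irreducible, contains $(t,u)$, and dominates $U_\C$.

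Choose a proper, generically finite surjection $\widetilde S\to S$, with $\widetilde S$ smooth and irreducible, such that the Zariski closure $H$ of the monodromy group of $V_B\oplus V'_B$ on $\widetilde S$ is connected. The graph of $\sigma$ meets the open set over which $\widetilde S\to S$ is \'etale. So a piece of the graph lifts to a connected closed submanifold $\Gamma$ of a ball $\mathfrak B\subset\widetilde S$. This submanifold is Zariski dense in $\widetilde S$, and it maps isomorphically to an open subset of $U(\C)$. On $\mathfrak B$ we use the trivializations of $V_B$ and $V'_B$ coming from $t$ and $u$.

We have $H\subset G\times G'$. The first projection is surjective by Property \ref{prty1}, because $\widetilde S$ dominates $U_\C$. Hence $H\cap(G\times1)$ is normal in $G$. As $G$ is almost simple, this intersection is either $G$ or finite.

\emph{Suppose that it is $G$.} Then $H=G\times H'$, and $\check D_H=\check D\times\check D_{H'}$. Let $Z$ be the Zariski closure of $(P,P')(\Gamma)$ in this product. By \eqref{eq-match}, every point of $(P,P')(\Gamma)$ has the form $(h^{-1}F',F')$, with $F'\in\check D_{H'}$ and $h\in T$ invertible. Scalars act trivially on flags, so
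\begin{equation}\label{eq-codimZ}
\dim Z\leq\dim\check D_{H'}+b-1,\qquad\text{and thus}\qquad \codim Z\geq\Delta-b+1>\delta .
\end{equation}

Let $A\subset\mathfrak B$ be the preimage of $Z$. We claim that some component of $A$ containing $\Gamma$ has codimension at most $\delta$. Shrink $\mathfrak B$ around a point of $\Gamma$ that lies on no component of $A$ other than those containing $\Gamma$. It is then enough to show that $\dim A\geq\dim S-\delta$. The map
\[
\theta=(\mathrm{pr}_U,P'):\mathfrak B\longrightarrow U(\C)\times\check D_{H'}
\]
has rank at most $N+\delta$ everywhere, so its non-empty fibres have dimension at least $\dim S-N-\delta$. Since $P$ factors through $\mathrm{pr}_U$, the set $A$ is a union of fibres of $\theta$. Apply Sard's theorem to the strata of a smooth stratification of $A$. For almost all $t'\in\mathrm{pr}_U(\Gamma)$, the fibre of $A$ over $t'$ has dimension at most $\dim A-N$. This fibre contains the fibre of $\theta$ through the point of $\Gamma$ over $t'$. Hence $\dim A\geq\dim S-\delta$, which proves the claim.

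By \eqref{eq-codimZ} and Theorem \ref{thm-BT}, this component is not Zariski dense. But it contains $\Gamma$, a contradiction.

\emph{Therefore $H\to G'$ has finite kernel.} Since $\dim G'=\dim G$ and $H$ maps onto $G$, both projections induce isomorphisms of Lie algebras. For $b\geq9$, every automorphism of $\mathfrak{sp}_b(\C)$ or $\mathfrak{so}_b(\C)$ is conjugation by an isometry. So $V_B$ and $V'_B$ become isomorphic irreducible representations of $H$ over $\C$. It follows that $H^0(\widetilde S,\mathcal Hom(V_B,V'_B))$ is a one-dimensional $\Q$-vector space, spanned by an isomorphism. By the theorem of the fixed part \cite[4.1.2]{DelH}, it is a Hodge substructure of weight zero in every fibre. Being one-dimensional, it has type $(0,0)$. So the isomorphism respects the Hodge structures at every point of $\widetilde S$, and $\widetilde S\to S$ is surjective.
\end{proof}

\subsection{The general theorem}
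Let $L/K$ be finite, and let $t\in U(K)$ and $u\in U'(L)$. We say that $t$ and $u$ are \emph{matched} if, at all but finitely many primes of $L$, Frobenius has the same characteristic polynomial on $V_{l,t}$ as on $V'_{l,u}$. By the Weil conjectures this does not depend on $l$. By the Chebotarev density theorem it implies that the two representations of $G_L$ have the same semisimplification, for every choice of $l$.

\begin{thm}\label{thm-general}
Assume Properties \ref{prty1} and \ref{prty2}, and let $D\geq1$. Almost all $t\in U(K)$ have the following property. If $[L:K]\leq D$ and $u\in U'(L)$ is matched with $t$, then for every embedding $\iota:L\to\C$ the point $(t,u)$ lies on an isogeny correspondence.
\end{thm}

\begin{proof}
Take $c$, $\cL$ and the sets $\Omega_\fp$ from Lemma \ref{lma-regular}. For $\fp\in\cL$, let $k_\fp$ be the compositum of all extensions of $\Q_p$ of degree at most $D$. This is a finite extension. Let $B_\fp$ be given by Proposition \ref{prop-local} for $k=k_\fp$. The set $\Omega_\fp\setminus B_\fp$ is open, and its measure is at least $c$.

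Let $\cL_0\subset\cL$ be finite. By Lemmas \ref{lma-sieve} and \ref{lma-irred}, every $t$ outside a set of upper density at most $(1-c)^{|\cL_0|}$ satisfies the following two conditions.
\begin{enumerate}
\item[(a)] We have $t\in\Omega_\fp\setminus B_\fp$ for some $\fp\in\cL_0$.
\item[(b)] Every open subgroup of $G_K$ acts irreducibly on $V_{l,t}$, and on $V_{p,t}$ for each residue characteristic $p$ occurring in $\cL_0$.
\end{enumerate}
Since $\cL_0$ can be arbitrarily large, it suffices to prove the property for such a point $t$.

Let $\fp$ be as in (a), and let $u\in U'(L)$ be matched with $t$. By (b), the equality of semisimplifications gives isomorphisms of $G_L$-modules
\[
V'_{l,u}\cong V_{l,t}\qquad\text{and}\qquad V'_{p,u}\cong V_{p,t}.
\]
The completion of $L$ at a prime above $\fp$ embeds in $k_\fp$, so we may regard $u$ as a point of $U'(k_\fp)$. The fibre $\cX_t$ has good reduction at $\fp$, so $V'_{l,u}$ is unramified over $k_\fp$. Proposition \ref{prop-local} gives a formal match at $(t,u)$ over a finite extension $k'$ of $k_\fp$. The embedding $\iota$ extends to a field embedding $k'\to\C$, which carries this to a formal match over $\C$. Now apply Proposition \ref{prop-AS}.
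\end{proof}

\begin{rmk}
The representation $V_{l,t}$ enters only to show that the unknown fibre $\cY_u$ has unramified cohomology at $\fp$. We never need $\cY_u$ itself to have good reduction.
\end{rmk}

\section{Application to hypersurfaces}\label{sec-app}

From now on $\cX\to U$ is the universal smooth hypersurface of degree $d$ in $\PP^{n+1}$, and \eqref{eq-range} is in force. We recall Griffiths' description of its cohomology; see \cite[Introduction]{Voi}. Let $r_j$ be the dimension of the degree $j$ part of the Jacobian ring, so that
\[
\sum_jr_js^j=(1+s+\cdots+s^{d-2})^{n+2}.
\]
The sequence $(r_j)$ is unimodal, and symmetric about $\kappa/2$, where $\kappa=(n+2)(d-2)$. The primitive Hodge numbers are $h^{n-q,q}=r_{(q+1)d-n-2}$, and the differential of the period map has rank at most $r_d$. Moreover
\[
b=\frac{(d-1)^{n+2}+(-1)^n(d-1)}{d}.
\]
At $(n,d)=(2,5)$, $(3,4)$, $(4,4)$, $(5,3)$ and $(6,3)$ this equals $52$, $60$, $183$, $42$ and $86$. Hence $b\geq42$ throughout \eqref{eq-range}. The monodromy group has finite index in the isometry group of the primitive lattice \cite{Bea}, and it is Zariski dense in the symplectic or orthogonal group. So Property \ref{prty1} holds.

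\begin{lma}\label{lma-ineq}
Property \ref{prty2} holds for $\cY=\cX$.
\end{lma}

\begin{proof}
We show that $r_d\leq b$ and that $\Delta\geq2b$.

If $n$ is even, then $r_{\kappa/2}$ is one of the Hodge numbers, so $r_d\leq r_{\kappa/2}\leq b$. If $n$ is odd, then $r_{(\kappa-d)/2}$ is one of them, and so $r_d\leq b$ provided that $3d\leq\kappa$. This covers all odd $n$ except in the cases $(3,4)$ and $(5,3)$. There $(r_d,b)$ is $(45,60)$ and $(35,42)$ respectively.

If $n$ is odd, then $\check D$ maps onto the Lagrangian Grassmannian, so
\[
\Delta\geq b(b+2)/8\geq2b.
\]
Let $n=2m$, and let $a=\dim F^{m+1}$. By \eqref{eq-range} we have $\kappa/2-d=m(d-2)-2\geq1$. Thus
\[
a\geq h^{m+1,m-1}=r_{\kappa/2-d}\geq r_1=n+2\geq4.
\]
Now $\check D$ maps onto a Grassmannian of isotropic subspaces of dimension $a$, so
\[
\Delta\geq ab-a(3a+1)/2.
\]
The right side is concave in $a$. At $a=4$ and $a=b/2$ it equals $4b-26$ and $b(b-2)/8$, and both are at least $2b$.
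\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Zeta-equivalent hypersurfaces are matched. By Lemma \ref{lma-ineq} and Theorem \ref{thm-general}, for almost all $X$ and every $Y$ as in the statement, the pair $(X,Y)$ lies on an isogeny correspondence $S$. This proves the first assertion.

Suppose that $(n,d)$ is a Torelli pair. In the range \eqref{eq-range}, isomorphic hypersurfaces are projectively equivalent. The points of $S$ with very general first coordinate are Zariski dense in $S$, and at these points the two hypersurfaces are projectively equivalent. The action of $\mathrm{PGL}_{n+2}$ on $U$ is proper \cite[Corollary 2.5 and Proposition 4.2]{GIT}. So projective equivalence is a closed relation, and it holds on all of $S$. In particular $X$ and $Y$ are projectively equivalent over $\C$, and hence over $\overline L$.

Outside a proper closed subset of $U$, a hypersurface has no non-trivial projective automorphism \cite[Theorem 5]{MM}. For such $X$ the projective equivalence is unique. It is therefore fixed by $G_L$, and so defined over $L$.
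\end{proof}

To allow an arbitrary second variety, we need to bound $\delta$ in terms of the Hodge numbers alone. The estimate in weight two is a simple case of Carlson's bounds \cite{Car}.

\begin{lma}\label{lma-any}
Let $n=2$ and $d\geq5$, or let $n=3$ and $d\geq6$. Then Property \ref{prty2} holds for every family $\cY\to U'$ with the same fibre dimension and primitive Hodge numbers as $\cX$.
\end{lma}

\begin{proof}
Write $a=h^{n,0}$ and $h=h^{n-1,1}$ for the primitive Hodge numbers.

For $n=2$ we have $b=2a+h$ and $\Delta=ah+a(a-1)/2$. The image of the differential of the period map is a subspace $\mathfrak a\subset\Hom(H^{2,0},H^{1,1})$. Writing $Q$ for the cup product, flatness of the connection gives
\[
Q(\xi\omega,\eta\omega')=Q(\eta\omega,\xi\omega')\qquad(\xi,\eta\in\mathfrak a,\ \ \omega,\omega'\in H^{2,0}).
\]
For fixed $\omega$ and $\omega'$, this says that the vectors $(\xi\omega,\xi\omega')$ form an isotropic subspace for a symplectic form on $H^{1,1}\oplus H^{1,1}$. That subspace has dimension at most $h$. Grouping a basis of $H^{2,0}$ in pairs, we get $\delta\leq h\lceil a/2\rceil$. Hence
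\[
\Delta-\delta-b\geq h(\lfloor a/2\rfloor-1)+a(a-5)/2 .
\]
This is positive for $d=5$, where $a=4$ and $h=44$, and for $d\geq6$, where $a\geq10$.

For $n=3$ we have $b=2a+2h$ and $\Delta=ah+(a+h)(a+h+1)/2$. Griffiths transversality gives $\delta\leq ah+h(h+1)/2$. So $\Delta-\delta\geq ah+a(a+1)/2$, and this is at least $b$ because $a\geq5$.
\end{proof}

The next lemma is implicit in Horikawa's classification of numerical quintics \cite{Hor}. We include the short proof.

\begin{lma}\label{lma-quintic}
Let $Y$ be a smooth projective surface in characteristic zero with geometric Picard number $1$, with $p_g=4$ and with $K_Y^2=5$. Then the canonical map embeds $Y$ as a quintic in $\PP^3$.
\end{lma}

\begin{proof}
We may assume that the ground field is algebraically closed. Since $p_g>1$ and the Picard number is $1$, the class $K_Y$ is ample. Since $K_Y^2$ is squarefree, it generates the group of divisors modulo numerical equivalence. Hence every canonical divisor is reduced and irreducible, and $|K_Y|$ has no fixed part.

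The image of the canonical map $\phi$ is non-degenerate in $\PP^3$. It is not a curve, since a general canonical divisor would then have at least three components. It is not a quadric, since a plane containing two general lines of the quadric would give a reducible canonical divisor. So the image is a surface $Y_0$ of degree at least $3$. From $\deg\phi\cdot\deg Y_0\leq5$ we see that $\phi$ is birational. A surface of degree at most $4$ has geometric genus at most $1$. Therefore $\deg Y_0=5$, and $|K_Y|$ has no base points.

As $K_Y$ is ample, $\phi$ is finite, so it is the normalization of $Y_0$. Finally $\phi^*\omega_{Y_0}=\phi^*\cO(1)=\omega_Y$. So the conductor is trivial, and $\phi$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-all}]
Fix a prime $l$, and discard the $X$ that fail the conclusion of Lemma \ref{lma-irred}. Let $Y$ be zeta-equivalent to $X_L$. By the Weil conjectures and the Chebotarev density theorem, $Y$ has dimension $n$, and the $l$-adic cohomology groups of $X$ and $Y$ have the same semisimplification in each degree. The Hodge--Tate decomposition then shows that $X$ and $Y$ have the same Hodge numbers.

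We claim that $Y$ has geometric Picard number $1$. For $n=3$ this follows from $b_2(Y)=1$. For $n=2$, an open subgroup of $G_L$ fixes all divisor classes in $H^2(Y_{\overline L},\Q_l(1))$. Its composition factors on this space are the trivial representation and an irreducible representation of dimension $b>1$, which proves the claim. Since $h^0(K_Y)\geq2$, it follows that $K_Y$ is ample.

For $n=2$, Noether's formula gives $K_Y^2=K_X^2$. For $n=3$, Yau's inequality \cite{Yau} and Riemann--Roch give
\[
0<K_Y^3\leq\tfrac83K_Y\cdot c_2(Y)=-64\chi(\cO_Y)=-64\chi(\cO_X).
\]
In both cases the Hilbert polynomial of $K_Y$ is determined by $K_Y^n$ and $\chi(\cO_Y)$. So it lies in a finite set that depends only on $n$ and $d$. By Matsusaka's theorem \cite{Mat}, a fixed multiple of $K_Y$ is very ample and has no higher cohomology. Thus $Y$ is the fibre at an $L$-point of one of finitely many Hilbert schemes over $K$.

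Stratify the open subschemes that parametrize smooth geometrically connected varieties into finitely many smooth connected quasi-projective varieties. Keep those strata $U'$ whose fibres have the Hodge numbers of $X$. These families $\cY\to U'$ do not depend on $X$, $L$ or $Y$, and they satisfy Property \ref{prty2} by Lemma \ref{lma-any}. In each case $H^n$ is the sum of the primitive cohomology and $H^{n-2}(-1)$, so the points corresponding to $X$ and $Y$ are matched. Apply Theorem \ref{thm-general} to each of the families. For almost all $X$, the primitive Hodge structures of $X$ and $Y$ are isomorphic. The rest of the cohomology is spanned by powers of the polarization, which proves the first assertion.

If $(n,d)=(2,5)$, then $p_g(Y)=4$ and $K_Y^2=5$. By Lemma \ref{lma-quintic}, the canonical map realizes $Y$ as a smooth quintic over $L$. Since $(2,5)$ is a Torelli pair, Theorem \ref{thm-main} gives $Y\cong X_L$.
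\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-tate}]
Let $X=\cX_t$ satisfy the conclusions of Lemma \ref{lma-irred} for $l$, and of Theorem \ref{thm-main} for $D=2$. Let $Y=\cX_u$. By Poincar\'e duality, a non-zero class as in the statement is a non-zero map $\alpha:V_{l,t}\to V_{l,u}$ that commutes with some open normal subgroup of $G_K$. By absolute irreducibility $\alpha$ is an isomorphism, and it spans the space of all such maps. So $G_K$ acts on the line spanned by $\alpha$ through a character $\chi$.

By Schur's lemma, $\alpha$ preserves the cup product up to a scalar. The group $G_K$ scales the two cup products by the same character, so $\chi^2=1$. Hence $\alpha$ commutes with $G_L$ for some $L$ with $[L:K]\leq2$. Then $X_L$ and $Y_L$ are zeta-equivalent, and Theorem \ref{thm-main} shows that they are projectively equivalent.

The class of the graph of this equivalence differs from its primitive K\"unneth component by a combination of products of hyperplane classes. So that component is algebraic. It is non-zero and commutes with $G_L$, so $\alpha$ is a multiple of it. If $n$ is odd, all other even-degree K\"unneth components of $X\times Y$ are spanned by products of hyperplane classes.
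\end{proof}

\appendix
\section{List of notation}\label{notation}

\noindent
\begin{tabular}{ll}
$G_K$ & the absolute Galois group of $K$\\
$B_K(x)$ & the points of $\PP^N(K)$ of height at most $x$\\
$\nu_\fp$ & the uniform probability measure on $\PP^N(K_\fp)$\\
$\cX\to U$, $\cY\to U'$ & the two families\\
$V_l$, $V_{\dR}$, $V_B$ & the primitive middle cohomology of $\cX$, of rank $b$\\
$G$ & the connected isometry group of the cup product\\
$\check D$, $\Delta$ & the $G(\C)$-orbit of a Hodge filtration, and its dimension\\
$\delta$ & the largest rank of the period map of $\cY$\\
$\cL$, $\Omega_\fp$ & the sieving primes and sets of Lemma \ref{lma-regular}\\
$B_\fp$ & the exceptional null set of Proposition \ref{prop-local}\\
$P$, $P'$ & the period maps of $\cX$ and $\cY$\\
$(E,F,\Phi)$ & horizontal sections, filtration and Frobenius of a chart\\
$r_j$ & the Hilbert function of the Jacobian ring
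\end{tabular}

\begin{thebibliography}{99}

\bibitem{Art} M. Artin, On the solutions of analytic equations, \emph{Invent. Math.} 5 (1968), 277--291.

\bibitem{BT} B. Bakker and J. Tsimerman, The Ax--Schanuel conjecture for variations of Hodge structures, \emph{Invent. Math.} 217 (2019), 77--94.

\bibitem{Bea} A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, in Lecture Notes in Math. 1194, Springer, 1986, 8--18.

\bibitem{Ber} L. Berger, Repr\'esentations $p$-adiques et \'equations diff\'erentielles, \emph{Invent. Math.} 148 (2002), 219--284.

\bibitem{BS} L. A. Betts and J. Stix, Galois sections and $p$-adic period mappings, \emph{Ann. of Math.} 201 (2025); numbering as in arXiv:2204.13674.

\bibitem{Car} J. Carlson, Bounds on the dimension of variations of Hodge structure, \emph{Trans. Amer. Math. Soc.} 294 (1986), 45--64.

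\bibitem{CK} E. Cattani and A. Kaplan, Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure, \emph{Invent. Math.} 67 (1982), 101--115.

\bibitem{CG} D. Cox and M. Green, Polynomial structures and generic Torelli for projective hypersurfaces, \emph{Compositio Math.} 73 (1990), 121--124.

\bibitem{DelH} P. Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES} 40 (1971), 5--57.

\bibitem{DelK3} P. Deligne, La conjecture de Weil pour les surfaces K3, \emph{Invent. Math.} 15 (1972), 206--226.

\bibitem{DD} J. Denef and L. van den Dries, $p$-adic and real subanalytic sets, \emph{Ann. of Math.} 128 (1988), 79--138.

\bibitem{Don} R. Donagi, Generic Torelli for projective hypersurfaces, \emph{Compositio Math.} 50 (1983), 325--353.

\bibitem{Duke} W. Duke, Elliptic curves with no exceptional primes, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 325 (1997), 813--818.

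\bibitem{Eke} T. Ekedahl, An effective version of Hilbert's irreducibility theorem, in \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989}, Birkh\"auser, 1990, 241--249.

\bibitem{Fal} G. Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, \emph{Invent. Math.} 73 (1983), 349--366.

\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Hor} E. Horikawa, On deformations of quintic surfaces, \emph{Invent. Math.} 31 (1975), 43--85.

\bibitem{KM} N. Katz and W. Messing, Some consequences of the Riemann hypothesis for varieties over finite fields, \emph{Invent. Math.} 23 (1974), 73--77.

\bibitem{Kis} M. Kisin, Local constancy in $p$-adic families of Galois representations, \emph{Math. Z.} 230 (1999), 569--593.

\bibitem{LSTX} A. Landesman, A. Swaminathan, J. Tao and Y. Xu, Surjectivity of Galois representations in rational families of abelian varieties, \emph{Algebra Number Theory} 13 (2019), 995--1038.

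\bibitem{Lang} S. Lang, Sur les s\'eries $L$ d'une vari\'et\'e alg\'ebrique, \emph{Bull. Soc. Math. France} 84 (1956), 385--407.

\bibitem{LV} B. Lawrence and A. Venkatesh, Diophantine problems and $p$-adic period mappings, \emph{Invent. Math.} 221 (2020), 893--999.

\bibitem{LZh} X. Lin and S. Zhang, Categorical Torelli and Fourier--Mukai partners of hypersurfaces, arXiv:2611.05915.

\bibitem{LZ} R. Liu and X. Zhu, Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems, \emph{Invent. Math.} 207 (2017), 291--343.

\bibitem{MM} H. Matsumura and P. Monsky, On the automorphisms of hypersurfaces, \emph{J. Math. Kyoto Univ.} 3 (1964), 347--361.

\bibitem{Mat} T. Matsusaka, Polarized varieties with a given Hilbert polynomial, \emph{Amer. J. Math.} 94 (1972), 1027--1077.

\bibitem{GIT} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, 3rd ed., Springer, 1994.

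\bibitem{Pey} E. Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano, \emph{Duke Math. J.} 79 (1995), 101--218.

\bibitem{Sch} P. Scholze, $p$-adic Hodge theory for rigid-analytic varieties, \emph{Forum Math. Pi} 1 (2013), e1.

\bibitem{Ser} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem{Shi} K. Shimizu, A $p$-adic monodromy theorem for de Rham local systems, \emph{Compositio Math.} 158 (2022), 2157--2205.

\bibitem{Tate} J. Tate, Conjectures on algebraic cycles in $l$-adic cohomology, in \emph{Motives}, Proc. Sympos. Pure Math. 55, Part 1, Amer. Math. Soc., 1994, 71--83.

\bibitem{Voi} C. Voisin, Schiffer variations and the generic Torelli theorem for hypersurfaces, \emph{Compositio Math.} 158 (2022), 89--122.

\bibitem{Yau} S.-T. Yau, Calabi's conjecture and some new results in algebraic geometry, \emph{Proc. Nat. Acad. Sci. U.S.A.} 74 (1977), 1798--1799.

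\end{thebibliography}

\end{document}
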